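\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\exc}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Differentiability of limit shapes]{The differentiability of \\ planar first-passage limit shapes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The limit shape of first-passage percolation has long been expected to have no corners. We regard a corner as an affine piece of the flux of a conservation law, where the separation of paths is bounded uniformly in time, and show that independent weights do not allow such a bound. It follows that the limit shape on $\Z^2$ has a $C^1$ boundary for every nonconstant weight distribution with finite mean and subcritical mass at zero. In higher dimensions the limit shape has no vertices, and hence is never a polytope. We also prove that the shape function of the corner growth model is differentiable for all nonconstant weights with a moment of order greater than two.
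\end{abstract}

\maketitle

\section{Introduction}

We consider first-passage percolation on $\Z^d$, $d\geq2$. The nearest-neighbour edges carry independent copies of a weight $\omega\geq0$, the passage time $T(\gamma)$ of a path $\gamma$ is the sum of its weights, and
\[
T(z,z')\coloneqq\inf\{T(\gamma):\gamma\text{ is a path from $z$ to $z'$}\}.
\]
Our standing assumptions are that
\begin{equation}\label{eq:assumptions}
\omega\text{ is not a.s.\ constant},\qquad \E\omega<\infty,\qquad \P(\omega=0)<p_c(d),
\end{equation}
where $p_c(d)$ is the threshold for bond percolation. At large distances $T(0,z)$ is then asymptotic to a deterministic norm $\mu(z)$, whose unit ball is the \emph{limit shape}. (Without the last assumption, $\mu$ vanishes identically.) The model goes back to Hammersley and Welsh \cite{HW}. No formula for $\mu$ is known, and it is a classical problem to decide whether the limit shape has a differentiable boundary, or even to rule out that it is a polygon; see \cite[Chapter 2]{ADH}.

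One step of our argument has an analogue in scalar conservation laws. For each constant $c$, Fjordholm, M{\ae}hlen and {\O}rke \cite{FMO} read the equation $\partial_tu+\partial_xf(u)=0$ as the transport of a signed mass $u-c$ along \emph{particle paths} with velocity $\frac{f(u)-f(c)}{u-c}$. In an entropy solution this mass may cancel, but it is never created. Their Proposition 5.5 in effect adds up this information for the two constants $c-k$ and $c+k$, and its proof shows that particle paths $x_t\leq y_t$ satisfy
\begin{equation}\label{eq:fmo}
y_t-x_t\leq y_0-x_0+\frac1k\int_{x_0}^{y_0}|u_0-c|\,dx+t\osc_{[c-k,c+k]}f'.
\end{equation}
If $f$ is affine on $[c-k,c+k]$ then the last term disappears: however long one waits, width has to be paid for by mass.

In percolation, $T(0,\cdot)$ plays the role of the primitive of $u$. The linear functions $\rho$ that touch $\mu$ from below are the primitives $cx-f(c)t$ of the constant states, and increments of $T-\rho$ measure the mass $u-c$. At a corner of the limit shape a whole interval of constant states touches $\mu$ in the same direction, which says that $f$ is affine on that interval. We will prove a lattice version of \eqref{eq:fmo} in this situation: a path which moves sideways by $\ell$ loses time of order $\ell$, regardless of its length. Such paths are too stiff to avoid the obstacles of a random environment, and this will be our contradiction.

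\subsection{Main results}

\begin{theorem}[Main Theorem]\label{thm:main}
Let $d=2$ and assume \eqref{eq:assumptions}. Then $\mu\in C^1(\R^2\setminus\{0\})$. In particular, the limit shape has a $C^1$ boundary and infinitely many extreme points.
\end{theorem}

No regularity is required of the law of $\omega$; it may be discrete or singular.

\begin{example}
Constant weights give a multiple of the $\ell^1$ norm, which has corners. If independence is replaced by stationarity and ergodicity, then polygons can occur as limit shapes \cite{HM}. Finally, strict convexity cannot be added to the conclusion, since a large atom at the bottom of the support can produce flat edges \cite{DL}.
\end{example}

The Main Theorem is the planar case of a result valid in all dimensions. For $\zeta\neq0$, let $\partial\mu(\zeta)$ be the set of linear functions $\rho\leq\mu$ with $\rho(\zeta)=\mu(\zeta)$. It is a compact convex set of dimension at most $d-1$, and we call $\zeta$ a \emph{vertex} if the dimension equals $d-1$.

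\begin{theorem}[Absence of vertices]\label{thm:vertices}
Let $d\geq2$ and assume \eqref{eq:assumptions}. Then $\mu$ has no vertices. Consequently, the limit shape is not a polytope, and $\mu$ is differentiable at $(1,0,\dots,0)$ and at $(1,\dots,1)$.
\end{theorem}

The argument also covers the corner growth model. Here the i.i.d.\ weights $\omega_z\geq0$ sit on the sites of $\Z^2$, and $G(z,z')$ is the maximum of $\omega_{v_1}+\dots+\omega_{v_n}$ over up-right paths $z=v_0,\dots,v_n=z'$. The analogue of $\mu$ is a concave \emph{shape function} $g$ on $[0,\infty)^2$.

\begin{theorem}[Corner growth]\label{thm:lpp}
Let $\omega\geq0$ be nonconstant with $\E\omega^p<\infty$ for some $p>2$. Then $g\in C^1((0,\infty)^2)$, and the function
\begin{equation}\label{eq:flux}
f(r)\coloneqq\min_{z\in[0,\infty)^2\setminus\{0\}}\frac{(1-r)z_1+rz_2}{g(z)}
\end{equation}
is strictly concave on $(0,1)$.
\end{theorem}

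The function \eqref{eq:flux} is the macroscopic flux of the associated exclusion process; exponential weights of mean one give $f(r)=r(1-r)$.

\subsection{Connections to prior work}
For laws whose limit shape has a flat edge, Auffinger and Damron \cite{AD} proved differentiability at the endpoints of that edge, so that these shapes are not polygons. Earlier nonpolygonal examples are due to Damron and Hochman \cite{DHo}. Dembin, Elboim and Peled \cite{DEP} found many extreme points for certain nearly constant laws. Bakhtin and Dow \cite{BD} proved differentiability for models in continuous space by shearing the environment, an operation which is not available on a lattice.

We also recall a 2026 announcement by OpenAI of strict convexity and differentiability in the plane for exponential weights, with differentiability for Gamma laws as well. We have not been able to consult it, so we cannot compare methods, and we claim no priority for those laws in the plane. We know of no earlier version of the three theorems above for general laws.

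Differentiability of the limit shape is a hypothesis in the work of Damron and Hanson on bigeodesics \cite{DH}. Lower bounds on its number of sides or extreme points enter the results of Hoffman on infinite geodesics and coexistence \cite{Hof}, and those of \cite{DEP} on coalescence and the midpoint problem. The Main Theorem verifies these hypotheses on the shape under \eqref{eq:assumptions}. Differentiability of $g$ is a similar hypothesis in the theory of Busemann functions for corner growth \cite{GRS}.

Proposition \ref{prop:width} resembles the estimate \eqref{eq:fmo} of \cite{FMO}; no theorem of that paper is needed. Our only quantitative input for first-passage percolation is the rate of convergence of Alexander \cite{Ale}, in the form given by Damron and Kubota \cite{DK}. Lemma \ref{lem:finite} is a version of the known fact that a tube is strictly slower than the full lattice (cf.\ Ahlberg \cite{Ahl}), and the counting in Proposition \ref{prop:growth} is a standard Peierls argument.

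\subsection{Overview of the paper}
Section \ref{sec:prelim} lists the results that we quote and introduces coordinates adapted to a vertex. In Section \ref{sec:confinement} we prove the lattice version of \eqref{eq:fmo}. In Section \ref{sec:blocking} we use it to estimate how long a tube must be before it delays every path, and deduce Theorems \ref{thm:main} and \ref{thm:vertices}. Section \ref{sec:lpp} treats the corner growth model.

\section{Preliminaries}\label{sec:prelim}

Paths are finite and may repeat vertices. The displacement of $\gamma=(v_0,\dots,v_n)$ is $\Delta\gamma\coloneqq v_n-v_0$, and $T_D$ denotes the passage time over paths with all vertices in $D$. We write $\|\cdot\|$ for the $\ell^1$ norm on $\R^d$ and $|\cdot|$ for the maximum norm on $\R^{d-1}$. Constants $C$ may change from line to line, and do not depend on the length scales $\ell$ and $s$ used below.

\subsection{First-passage percolation}

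\begin{theorem}[Shape theorem \cite{CD,Kes}]\label{thm:shape}
Assume that $\P(\omega=0)<p_c(d)$ and that the minimum of $2d$ independent weights has a finite $d$th moment. There is a norm $\mu$, invariant under permutations and sign changes of the coordinates, such that as $\|z\|\to\infty$,
\[
\mu(z)\leq\E T(0,z)=\mu(z)+o(\|z\|),\qquad T(0,z)=\mu(z)+o(\|z\|)\quad\text{a.s.}
\]
\end{theorem}

\begin{theorem}[Rate of convergence \cite{DK}]\label{thm:rate}
Assume that $\P(\omega=0)<p_c(d)$ and that the minimum of $d$ independent weights has a finite second moment. Then for $\|z\|\geq2$ and $\lambda\geq0$,
\begin{gather*}
\E T(0,z)\leq\mu(z)+C\sqrt{\|z\|\log\|z\|},\\
\P\bigl(T(0,z)\leq\E T(0,z)-\lambda\sqrt{\|z\|}\bigr)\leq e^{-\lambda^2/C}.
\end{gather*}
\end{theorem}

Both moment conditions follow from $\E\omega<\infty$, since $\P(\omega>r)$ is then integrable and bounded by $\E\omega/r$. The positive and negative parts of $T(0,z)-\E T(0,z)$ have equal means, so the two theorems give
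\begin{equation}\label{eq:rate}
\E\bigl(T(0,z)-\mu(z)\bigr)_+\leq C\|z\|^{2/3},\qquad
\P\bigl(T(0,z)\leq\tfrac12\mu(z)\bigr)\leq Ce^{-\|z\|/C}.
\end{equation}

\subsection{Constant states}\label{sec:states}
Until the end of Section \ref{sec:blocking} we assume \eqref{eq:assumptions} and, aiming at a contradiction, that $\zeta$ is a vertex with $\mu(\zeta)=1$.

Choose a linear function $t$ in the relative interior of $\partial\mu(\zeta)$ and a linear map $x\colon\R^d\to\R^{d-1}$ with kernel $\R\zeta$. Then $(t,x)$ are coordinates on $\R^d$, and
\[
\partial\mu(\zeta)=\{\rho_c: c\in\mathcal C\},\qquad \rho_c\coloneqq t+c\cdot x,
\]
where $\mathcal C\subset\R^{d-1}$ is compact and convex and has $0$ in its interior. Let $c_1,\dots,c_{2d-2}$ be the points where $\partial\mathcal C$ meets the coordinate axes. For some $k\in(0,1]$,
\begin{equation}\label{eq:k}
\max_i c_i\cdot x(z)\geq k|x(z)|\qquad\text{for all }z\in\R^d.
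\end{equation}
Thus $\mu\geq t+k|x|$, and as $\mu$ is even, also $\mu\geq k|x|$.

The \emph{excess} of a path relative to the state $c$ is
\[
\exc_c(\gamma)\coloneqq T(\gamma)-\rho_c(\Delta\gamma),\qquad \exc\coloneqq\exc_0.
\]
It is additive under concatenation, and
\begin{equation}\label{eq:identity}
\exc(\gamma)=\exc_c(\gamma)+c\cdot x(\Delta\gamma).
\end{equation}
For $z\in\R^d$, the infinite \emph{tube} of radius $\ell$ around $z+\R\zeta$ is
\[
U(z,\ell)\coloneqq\{v\in\Z^d:|x(v-z)|\leq\ell\}.
\]

\section{Confinement of paths}\label{sec:confinement}

In this section we prove the counterpart of \eqref{eq:fmo}. As for conservation laws, we first obtain an inequality for one constant state at a time, and then combine states on opposite sides of $c=0$.

\subsection{An entropy inequality}
The following result takes the place of the principle that mass is not created. It is essential that the length of the path is unrestricted.

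\begin{proposition}[No negative excess]\label{prop:entropy}
Let $c\in\partial\mathcal C$ and $\eps>0$. The probability that some path in $U(0,\ell)$ starting at $0$ satisfies $\exc_c(\gamma)\leq-\eps\ell$ tends to zero as $\ell\to\infty$.
\end{proposition}

The idea is to visit a sequence of disjoint tubes and to use such a path whenever there is one. For this we need to know that changing tubes is almost free. Write $\rho\coloneqq\rho_c$. Since $c\in\partial\mathcal C$, there is a vector $\nu\neq0$ with $t(\nu)=0$ such that $x(\nu)$ is an outer normal to $\mathcal C$ at $c$. After scaling $\nu$, one of the functions $\xi\in\{\pm x_1,\dots,\pm x_{d-1}\}$ satisfies $\xi(\nu)=1$. Set
\[
D\coloneqq\{0\}\cup\{z\in\Z^d:\rho(z)>0,\ \xi(z)\geq-\ell/2\}.
\]

\begin{lemma}[Changing tubes]\label{lem:sidestep}
Let $\eta>0$. For all large $\ell$ there is a $v\in\Z^d$ such that
\[
\xi(v)\geq4\ell\qquad\text{and}\qquad\E\bigl(T_D(0,v)-\rho(v)\bigr)_+\leq\eta\ell.
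\]
\end{lemma}

\begin{proof}
The directional derivative of a convex function is the support function of its subdifferential. By the choice of $\nu$ we therefore have
\[
\mu(\zeta+h\nu)=\rho(\zeta+h\nu)+o(h)\quad\text{as }h\downarrow0,\qquad\text{while}\qquad\xi(\zeta+h\nu)=h.
\]
Fix a small $h>0$ and let $y$ be a lattice point nearest to a large multiple of $\zeta+h\nu$. By Theorem \ref{thm:shape} we can arrange that
\[
\rho(y)>0,\qquad\xi(y)>0,\qquad\E T(0,y)<\rho(y)+\tfrac15\eta\,\xi(y).
\]
By dominated convergence, the last inequality also holds for $T_Q(0,y)$, where $Q$ is a large cube containing $0$ and $y$. Choose a lattice point $y_0$ on a coordinate axis such that $\rho>0$ on $y_0+Q$. None of these choices depends on $\ell$.

Let $j\coloneqq\lceil(4\ell+|\xi(y_0)|)/\xi(y)\rceil$ and $v\coloneqq y_0+jy$, so that $\xi(v)\geq4\ell$. For large $\ell$, the straight path $\gamma_0$ from $0$ to $y_0$ and all the cubes $Q_i\coloneqq y_0+iy+Q$, $i\geq0$, lie in $D$. Hence
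\[
T_D(0,v)\leq T(\gamma_0)+\sum_{i=0}^{j-1}T_{Q_i}\bigl(y_0+iy,\,y_0+(i+1)y\bigr).
\]
The summands are integrable, identically distributed and finitely dependent, so they obey the law of large numbers in $L^1$. The expectation in the lemma is thus at most $\frac15\eta j\xi(y)+o(j)=\frac45\eta\ell+o(\ell)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:entropy}]
Fix $\eta>0$, let $\ell$ and $v$ be as in Lemma \ref{lem:sidestep}, and let $q$ be the probability in question. We will show that $q\leq4\eta/\eps$.

\textit{One tube.} Call $w$ \emph{favourable} if there is a path $\gamma$ from $0$ to $w$ in $U(0,\ell)\cap\{\rho\leq\rho(w)\}$ with $\exc_c(\gamma)\leq-\eps\ell$. This forces $\rho(w)>0$. Stopping a path at a vertex where $\rho$ is maximal cannot increase $\exc_c$, so a favourable point exists with probability $q$. Choose $L$ so that the finite set
\[
U(0,\ell)\cap\{0<\rho\leq L\}
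\]
contains a favourable point with probability at least $q/2$. List this set in order of nondecreasing $\rho$, and let $W$ be its first favourable point, or $W\coloneqq0$ if there is none.

For $w\neq0$, the event $\{W=w\}$ depends only on edges with both endpoints in $\{\rho\leq\rho(w)\}$. No such edge lies in $w+D$, so the event is independent of
\[
X_w\coloneqq\bigl(T_{w+D}(w,w+v)-\rho(v)\bigr)_+.
\]
Consequently $\E X_W\leq\E X_0+\sum_{w\neq0}\P(W=w)\,\E X_w\leq2\eta\ell$. Both $U(0,\ell)$ and $W+D$ lie in the half-space $H\coloneqq\{\xi\geq-3\ell/2\}$. The integrable random variable
\[
R\coloneqq T_H(0,W+v)-\rho(W+v)
\]
therefore satisfies $R\leq-\eps\ell\,\mathbf 1_{\{W\neq0\}}+X_W$, and so
\begin{equation}\label{eq:cycle}
\E R\leq-\tfrac12q\eps\ell+2\eta\ell.
\end{equation}

\textit{Many tubes.} Let $z_0\coloneqq0$. Given $z_m$, define $(W_m,R_m)$ in the same way as $(W,R)$, but with $z_m$ as the origin, and put $z_{m+1}\coloneqq z_m+W_m+v$. Then $\xi(z_{m+1})\geq\xi(z_m)+3\ell$. The event that $W_0,\dots,W_{m-1}$ take prescribed values depends only on the weights in the corresponding tubes $U(z_i,\ell)$, $i<m$. These tubes lie in $\{\xi\leq\xi(z_m)-2\ell\}$, which is disjoint from $z_m+H$. Hence every $R_m$ has the same law as $R$.

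The increments of $z_m$ are bounded (recall that $\ell$ and $L$ are fixed). By the triangle inequality, the bound $\rho\leq\mu$ and Theorem \ref{thm:shape},
\[
\frac1m\sum_{i=0}^{m-1}R_i\geq\frac{T(0,z_m)-\mu(z_m)}{m}\to0\qquad\text{a.s.\ as }m\to\infty.
\]
Averages of identically distributed integrable variables are uniformly integrable, so Fatou's lemma applies and gives $\E R\geq0$. With \eqref{eq:cycle} this yields $q\leq4\eta/\eps$.
\end{proof}

\subsection{The width of a path}

\begin{proposition}[Excess controls width]\label{prop:width}
Fix $K\geq1$ and $\eps>0$. For $z\in\R^d$, let $\mathcal G(z)$ be the event that
\[
k|x(\Delta\gamma)|\leq\exc(\gamma)+\eps\ell
\]
for every path $\gamma$ in $U(z,K\ell)$ whose first or last vertex $v$ satisfies $|t(v-z)|\leq\ell$. Then $\inf_z\P(\mathcal G(z))\to1$ as $\ell\to\infty$.
\end{proposition}

\begin{proof}
Reflecting a path through the origin and reversing it preserves $\Delta\gamma$, and the reflection preserves the law of the weights. It is therefore enough to consider paths whose first vertex lies in
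\[
P\coloneqq\{v\in U(z,K\ell):|t(v-z)|\leq\ell\}.
\]
Let $h>0$ be small, and choose $\mathcal N\subset P$ such that every point of $P$ is within distance $h\ell$ of $\mathcal N$, with $\#\mathcal N$ bounded independently of $z$ and $\ell$. With probability tending to one, uniformly in $z$, the following hold for all $y\in\mathcal N$:
\begin{enumerate}
\item[(i)] every lattice point within distance $h\ell$ of $y$ is reached from $y$ by a path $\gamma'$ in $U(y,\ell)$ with $T(\gamma')\leq Ch\ell$, where $C$ does not depend on $h$;
\item[(ii)] every path in $U(y,2K\ell)$ starting at $y$ has $\exc_{c_i}\geq-\eps\ell/2$ for all $i$.
\end{enumerate}
Indeed, (ii) is Proposition \ref{prop:entropy}. Theorem \ref{thm:shape} gives the bound on $T(\gamma')$ in (i). Since $\mu\geq k|x|$, it also shows that leaving $U(y,\ell)$ takes time at least $k\ell/2$, which exceeds $Ch\ell$ for small $h$.

Now let $\gamma$ be a path in $U(z,K\ell)$ starting in $P$, and precede it by a path $\gamma'$ from (i). For small $h$ we have $\exc_{c_i}(\gamma')\leq\eps\ell/2$, so (ii) implies $\exc_{c_i}(\gamma)\geq-\eps\ell$ for all $i$. The result follows from \eqref{eq:identity} and \eqref{eq:k}.
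\end{proof}

\section{The blocking length of a tube}\label{sec:blocking}

We now ask how long a tube of radius $\ell$ must be in order to delay every path by $\ell$. Proposition \ref{prop:width} will imply that this length grows almost linearly in $\ell$, whereas \eqref{eq:rate} implies that it exceeds $\ell^{5/4}$.

Let $\beta$ be the largest change of $t$ along an edge, and let $\ell$ be large compared to $\beta$. For $z\in\R^d$ and $s\geq\ell$, define the box
\[
B(z,s,\ell)\coloneqq\{v\in U(z,\ell):0\leq t(v-z)<s\}.
\]
A \emph{crossing} is a path in the box from $\{t(\cdot-z)\leq\beta\}$ to $\{t(\cdot-z)\geq s-\beta\}$. Any path $\gamma$ in $U(z,\ell)$ from the first of these sets to the second contains a crossing $\gamma'$: stop at the first visit to the second set, and start at the last earlier visit to the first. If the values of $t(\cdot-z)$ at the endpoints of $\gamma$ are within $\beta$ of $0$ and $s$, then, since the weights are nonnegative,
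\begin{equation}\label{eq:subpath}
\exc(\gamma')\leq\exc(\gamma)+4\beta.
\end{equation}
We fix the constants $\Lambda\coloneqq8\sum_{a\in\Z^{d-1}}2^{-|a|}$ and $\delta\coloneqq(4\Lambda)^{-4}$.

\begin{definition}
The box $B(z,s,\ell)$ is \emph{blocked} if all its crossings satisfy $\exc(\gamma)\geq\ell$. The \emph{blocking length} $\tau(\ell)$ is the least integer $s\geq\ell$ such that
\[
\P\bigl(B(z,s,\ell)\text{ is blocked}\bigr)\geq1-\delta\qquad\text{for all }z\in\R^d.
\]
\end{definition}

\subsection{Upper bounds}
The next lemma is the only step that uses that $\omega$ is nonconstant.

\begin{lemma}\label{lem:finite}
For all large $\ell$ we have $\tau(\ell)<\infty$.
\end{lemma}

\begin{proof}
Choose $0\leq b_0<b_1\leq b_2$ such that $\{\omega\leq b_0\}$ and $\{b_1\leq\omega\leq b_2\}$ have positive probability. For a large integer $L$ and $0\leq i<\lfloor s/(3L)\rfloor$, consider the nested boxes
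\[
S_i\coloneqq B\bigl(z+(3i+1)L\zeta,L,\ell\bigr)\subset S_i^+\coloneqq B\bigl(z+3iL\zeta,3L,3\ell\bigr).
\]
Call $S_i$ an \emph{obstacle} if the edges in $S_i$ have weights in $[b_1,b_2]$ and all other edges in $S_i^+$ have weights at most $b_0$. These events are independent, with probabilities bounded below by some $q=q(L,\ell)>0$.

A crossing of $S_i$ has at least $L\|\zeta\|-C\ell$ edges. Its endpoints are also joined by a detour in $S_i^+$, which moves out to a line on which $|x(\cdot-z)|=2\ell$, follows a coordinatewise monotone lattice approximation of that line in the direction $\zeta$, and moves back in. The detour has at most $L\|\zeta\|+C\ell$ edges, of which at most $C\ell$ lie in $S_i$. At an obstacle it therefore saves at least $(b_1-b_0)L\|\zeta\|-Cb_2\ell$. We fix $L$ so that this is at least $1$.

A crossing $\gamma$ of $B(z,s,\ell)$, say from $v$ to $v'$, contains disjoint crossings of all the $S_i$. Taking the detour at each obstacle shows that
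\[
\exc(\gamma)\geq T(v,v')-\mu(v'-v)+\#\{\text{obstacles}\}.
\]
Let $s\to\infty$ with $\ell$ and $L$ fixed. With probability tending to one, uniformly in $z$, there are at least $qs/(6L)$ obstacles. The number of possible pairs $v,v'$ is bounded, and $T(v,v')-\mu(v'-v)=o(s)$ in probability by Theorem \ref{thm:shape}. Hence the box is blocked with probability tending to one, uniformly in $z$.
\end{proof}

\begin{proposition}[Almost linear growth]\label{prop:growth}
Let $C_0\coloneqq\lceil16/k\rceil$. For every integer $K\geq1$ there is an $\ell_K$ such that
\[
\tau(K\ell)\leq C_0K\,\tau(\ell)\qquad\text{for all }\ell\geq\ell_K.
\]
\end{proposition}

\begin{proof}
Put $s\coloneqq\tau(\ell)$, $N\coloneqq C_0K$ and $\eps\coloneqq k/32$, and fix $z\in\R^d$. We must show that $B\coloneqq B(z,Ns,K\ell)$ is blocked with probability at least $1-\delta$. In this proof the coordinates of points are measured from $z$. For $1\leq j\leq N$ and $a\in\Z^{d-1}$, let $B_{j,a}$ be the box of length $s$ and radius $\ell$ based at the point $(t,x)=((j-1)s,\ell a)$.

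By Proposition \ref{prop:width}, the event $\mathcal G\coloneqq\bigcap_{j=0}^N\mathcal G(z+js\zeta)$ has probability at least $1-\delta/2$ once $\ell$ is large, whatever the values of $s$ and $z$. Suppose that $\mathcal G$ occurs and that $B$ has a crossing $\gamma$ with $\exc(\gamma)<K\ell$. Let $v_0$ and $v_N$ be its endpoints, and for $0<j<N$ let $v_j$ be its first vertex with $t\geq js$. Then $|t(v_j)-js|\leq\beta$ for all $j$. Let $\gamma_j$ be the part of $\gamma$ from $v_{j-1}$ to $v_j$, and set
\[
r_j\coloneqq\max_{v\in\gamma_j}|x(v)-x(v_{j-1})|,\qquad m_j\coloneqq\exc(\gamma_j)+2\eps\ell.
\]
Split $\gamma_j$ at a vertex attaining $r_j$. Applying $\mathcal G(z+(j-1)s\zeta)$ to the first part and $\mathcal G(z+js\zeta)$ to the second, we obtain
\begin{equation}\label{eq:budget}
0\leq kr_j\leq m_j,\qquad\text{while}\qquad\sum_{j=1}^Nm_j<(K+2\eps N)\ell\leq\frac{kN\ell}8.
\end{equation}

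Choose $a_j\in\Z^{d-1}$ with $|x(v_{j-1})-\ell a_j|\leq\ell/2$. Then $|a_1|\leq K$ and $|a_{j+1}-a_j|\leq1+r_j/\ell$, so by \eqref{eq:budget},
\begin{equation}\label{eq:skeleton}
|a_1|+\sum_{j=1}^{N-1}|a_{j+1}-a_j|\leq3N.
\end{equation}
Again by \eqref{eq:budget}, at least $N/2$ indices satisfy $m_j<k\ell/2$. For such an index $r_j<\ell/2$, so $\gamma_j$ stays in the tube of $B_{j,a_j}$. By \eqref{eq:subpath} it contains a crossing with excess less than $\ell/2+4\beta<\ell$, and so $B_{j,a_j}$ is not blocked.

We have found a sequence satisfying \eqref{eq:skeleton} for which at least half of the boxes $B_{j,a_j}$ are not blocked. The number of sequences satisfying \eqref{eq:skeleton} is at most $2^{3N}\bigl(\sum_a2^{-|a|}\bigr)^N=\Lambda^N$. For a fixed sequence the $N$ boxes are disjoint, so they are blocked independently, each with probability at least $1-\delta$. Since $N\geq4$, we conclude that
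\[
\P(B\text{ is not blocked})\leq\frac\delta2+\Lambda^N2^N\delta^{N/2}=\frac\delta2+2^{-N}\delta^{N/4}\leq\delta.\qedhere
\]
\end{proof}

\subsection{A lower bound}

\begin{proposition}[Superlinear growth]\label{prop:lower}
For all large $\ell$ we have $\tau(\ell)>\ell^{5/4}$.
\end{proposition}

\begin{proof}
We show that the probability that $B(0,s,\ell)$ is blocked tends to zero, uniformly for $\ell\leq s\leq\ell^{5/4}$. Let $h\coloneqq k/8$ and $n\coloneqq\lceil s/(h\ell)\rceil\leq C\ell^{1/4}$. Choose lattice points $y_i$ within bounded distance of $(is/n)\zeta$, with $y_0=0$ and $|t(y_n)-s|\leq\beta$. As $\mu(y_{i+1}-y_i)\leq s/n+C$, the first bound in \eqref{eq:rate} gives
\[
\E\sum_{i=0}^{n-1}\Bigl(T(y_i,y_{i+1})-\frac sn\Bigr)_+\leq Cn\ell^{2/3}\leq C\ell^{11/12}.
\]
By Markov's inequality there are, with probability tending to one, paths $\gamma_i$ from $y_i$ to $y_{i+1}$ such that
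\[
T(\gamma_i)\leq2h\ell\quad\text{for all }i,\qquad\sum_iT(\gamma_i)\leq s+h\ell.
\]
If some $\gamma_i$ leaves $U(0,\ell)$, then it has a vertex $v$ with $|x(v-y_i)|\geq\ell/2$, and
\[
T(y_i,v)\leq\tfrac14k\ell\leq\tfrac12\mu(v-y_i).
\]
Summing the second bound in \eqref{eq:rate} over $i$ and $v$ shows that this has probability tending to zero. In the remaining case, \eqref{eq:subpath} shows that the concatenation of the $\gamma_i$ contains a crossing with excess at most $h\ell+5\beta<\ell$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:vertices}]
Suppose that $\mu$ has a vertex. Choose an integer $K>C_0^4$ and then a large $\ell\geq\ell_K$. By Propositions \ref{prop:growth} and \ref{prop:lower},
\[
(K^j\ell)^{5/4}<\tau(K^j\ell)\leq(C_0K)^j\tau(\ell)\qquad\text{for all }j\geq1.
\]
This is impossible, since $C_0K<K^{5/4}$ and $\tau(\ell)$ is finite by Lemma \ref{lem:finite}. Hence $\mu$ has no vertices, and its unit ball is not a polytope.

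If $d=2$, then every $\partial\mu(\zeta)$ is a single point. The convex function $\mu$ is therefore differentiable away from the origin, and hence $C^1$ there.

For general $d$, let $\zeta$ be $(1,0,\dots,0)$ or $(1,\dots,1)$. The differences of elements of $\partial\mu(\zeta)$ span a proper subspace of $\zeta^\perp$, which is invariant under the lattice symmetries that fix $\zeta$. These act irreducibly on $\zeta^\perp$, so the subspace is trivial and $\mu$ is differentiable at $\zeta$.
\end{proof}

\section{The corner growth model}\label{sec:lpp}

In this section $\omega$ is as in Theorem \ref{thm:lpp}. We use the following results of Martin \cite{Mar}, valid for nonnegative weights with $\int_0^\infty\P(\omega>r)^{1/2}\,dr<\infty$. The shape function is concave, continuous and homogeneous of degree one. As $\|z\|\to\infty$ in the first quadrant, $G(0,z)=g(z)+o(\|z\|)$ a.s.\ and $g(z)\geq\E G(0,z)=g(z)+o(\|z\|)$. Moreover,
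\begin{gather}
g(z)\leq C\|z\|\int_0^\infty\P(\omega>r)^{1/2}\,dr\qquad\text{with an absolute constant }C,\label{eq:martin1}\\
g(1,h)=g(h,1)=\E\omega+2\sqrt{h\operatorname{Var}\omega}+o(\sqrt h)\qquad\text{as }h\downarrow0.\label{eq:martin2}
\end{gather}

\begin{proof}[Proof of Theorem \ref{thm:lpp}]
All paths are now up-right. Put $T(\gamma)\coloneqq-\sum_{i\geq1}\omega_{v_i}$, $\mu\coloneqq-g$ and $t(z)\coloneqq z_1+z_2$. Suppose that $\mu$ is not differentiable at some $\zeta\in(0,\infty)^2$ with $t(\zeta)=1$. Its subgradients at $\zeta$ are then $\rho_c=\rho_0+cx$, $|c|\leq1$, for a linear function $\rho_0$ and a nonzero linear function $x$ with $x(\zeta)=0$. Define $\exc_c$, $\exc$ and the tubes as before, with $\mathcal C=[-1,1]$ and $k=1$. As the weights are nonnegative,
\begin{equation}\label{eq:trivial}
\exc_c(\gamma)\leq Cn\qquad\text{for every path with $n$ steps.}
\end{equation}
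Boxes are based at points with $t(z)\in\Z$, and consist of the sites of $U(z,\ell)$ with $0<t(\cdot-z)\leq s$. A crossing is a path in $U(z,\ell)$ from level $t(z)$ to level $t(z)+s$; its passage time involves only the weights in the box. Blocked boxes and $\tau$ are defined as before. We go through the steps of the previous two sections.

\textit{Confinement.} In Lemma \ref{lem:sidestep} we take $D\coloneqq\{\xi\geq-\ell/2\}$, $y_0\coloneqq0$, and let $Q$ be the rectangle with corners $0$ and $y$.

In Proposition \ref{prop:entropy} we call $w$ favourable if some path from $0$ to $w$ in the tube has $\exc_c\leq-\eps\ell$, and we list the points of $U(0,\ell)\cap\{0<t\leq L\}$ in order of nondecreasing $t$. For $w\neq0$ the event $\{W=w\}$ depends on the weights in $\{t\leq t(w)\}$, while $X_w$ depends on those in $\{t>t(w)\}$. The rest of that proof is unchanged.

In Proposition \ref{prop:width} we choose $\mathcal N$ so that each point of $P$ is the end of a path with between $1$ and $h\ell$ steps starting in $\mathcal N$, and we use the radius $3K\ell$ in (ii). Then \eqref{eq:trivial} replaces (i). After reflection and reversal, a path counts the weight of its first vertex instead of its last. This does no harm: when it is preceded by $\gamma'$ both weights are counted, which only lowers the excess of the concatenation.

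\textit{Upper bounds on $\tau$.} In Lemma \ref{lem:finite} we call $S_i$ an obstacle if the weights are at most $b_0$ in $S_i$ and at least $b_1$ in $S_i^+\setminus S_i$. Both components of $\zeta$ are positive, so the detour can be made up-right: it moves out by horizontal steps and back in by vertical ones. It saves at least $b_1(L-C\ell)-b_0L$. The proof of Proposition \ref{prop:growth} applies with $\beta=0$, and \eqref{eq:subpath} is not needed because $\gamma_j$ is itself a crossing.

\textit{A lower bound on $\tau$.} For a large integer $n$, let $M\coloneqq n^{1/4}$, and let $G^M$ and $g^M$ correspond to the weights $\min(\omega,M)$. Put $\theta\coloneqq\min\bigl(\frac{p-2}8,\frac15\bigr)$. Applying \eqref{eq:martin1} to $(\omega-M)_+$ gives
\[
g(\zeta)-g^M(\zeta)\leq CM^{1-p/2}\leq Cn^{-\theta}.
\]
For $y$ in the first quadrant with $t(y)=n$, let $F_y\coloneqq G^M(0,y)+\rho_0(y)$, and let $A\coloneqq\max_y\E F_y$. Changing the weights on one level of $t$ changes $F_y$ by at most $M$, so the Azuma--Hoeffding bound gives
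\begin{equation}\label{eq:azuma}
\E e^{\lambda(F_y-\E F_y)}\leq e^{\lambda^2M^2n/2}\qquad\text{for all }\lambda\in\R.
\end{equation}
Let $t(z)=jn$ and $\lambda>0$. Summing over the positions of a path at the levels $n,2n,\dots,jn$ and using independence, we find that
\[
\E e^{\lambda(G^M(0,z)+\rho_0(z))}\leq\Bigl((n+1)e^{\lambda A+\lambda^2M^2n/2}\Bigr)^j.
\]
Apply Jensen's inequality and let $j\to\infty$ with $z/(jn)\to\zeta$. Since $\rho_0(\zeta)=-g(\zeta)$, this yields
\[
-Cn^{1-\theta}\leq A+\tfrac12\lambda M^2n+\lambda^{-1}\log(n+1),
\]
and the choice $\lambda=n^{-3/4}$ shows that $A\geq-Cn^{1-\theta}$. Let $y$ attain the maximum $A$. From $|x(y)|\leq\mu(y)-\rho_0(y)\leq-A$, from $G\geq G^M$ and from \eqref{eq:azuma} we get
\begin{equation}\label{eq:step}
|x(y)|+\E\bigl(T(0,y)-\rho_0(y)\bigr)_+\leq Cn^{1-\theta}.
\end{equation}

Now let $\ell\leq s\leq\ell^{1+\theta/2}$, and take $n\coloneqq\lfloor h\ell\rfloor$ for a small constant $h$. Join the points $0,y,\dots,\lfloor s/n\rfloor y$ by optimal paths, and continue to level $s$ with fewer than $n$ arbitrary steps. By \eqref{eq:step}, these points have $|x|=o(\ell)$, and the positive parts of the excesses of the optimal paths have a total mean of $o(\ell)$. For small $h$ the resulting path therefore stays in $U(0,\ell)$, and by \eqref{eq:trivial} its excess is less than $\ell$ with probability tending to one. Thus $\tau(\ell)>\ell^{1+\theta/2}$ for all large $\ell$.

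\textit{Conclusion.} Taking $K>C_0^{2/\theta}$, we reach the same contradiction as in Section \ref{sec:blocking}. Hence $g$ is differentiable on $(0,\infty)^2$, and $C^1$ by concavity.

The function $f$ is concave, being a minimum of affine functions. Suppose that it is affine on an open interval $I\subset(0,1)$, and let $\zeta$ be a minimizer in \eqref{eq:flux} for some $r_0\in I$. The corresponding affine function of $r$ lies above $f$ and touches it at $r_0$, so it equals $f$ on $I$. It follows that the distinct linear functions
\[
z\mapsto\frac{(1-r)z_1+rz_2}{f(r)},\qquad r\in I,
\]
all lie above $g$ and touch it at $\zeta$. By \eqref{eq:martin2} the point $\zeta$ cannot lie on an axis, and by differentiability it cannot lie in the open quadrant. Hence $f$ is strictly concave.
\end{proof}

\section{Conclusions and future work}

We have shown that independent, nonconstant weights remove every corner from a planar limit shape. At a corner, one inequality for each extreme constant state bounds the width of a path by its excess, just as \eqref{eq:fmo} bounds the separation of particle paths by their mass. The blocking length of a tube would then grow almost linearly with its radius, which the known rate of convergence forbids.

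For $d\geq3$ we have excluded vertices, but we have not proved differentiability in every direction. At a ridge of the limit shape, paths would be confined to slabs rather than tubes, and the finite net in Proposition \ref{prop:width} would no longer be available. We have also left open the case $\E\omega=\infty$, in which Lemma \ref{lem:sidestep} needs a substitute, and our results say nothing about strict convexity of the limit shape.

Lattice directed polymers are a natural next case. There one has to control sums over paths, which calls for a stronger form of Proposition \ref{prop:entropy}.

\end{document}
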